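# Free Hilbert transforms are of weak type (1,1)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free Hilbert transforms of Mei and Ricard are of weak type (1,1), with an absolute constant, on every tracial amalgamated free product. The same holds for their two-sided versions and for the Hilbert transforms of groups acting isometrically on real trees. Consequently their $L_p$ norms are $O(p)$ as $p\to\infty$. This order is optimal and improves the known bound $O(p^{\log_2(1+\sqrt2)})$. The proof adapts Randrianantoanina's resolvent method for subdiagonal algebras, with a self-adjoint $2\times2$ matrix in place of the analytic function $w+i\tilde w$.

## 1. Introduction

Let $M$ be a von Neumann algebra with a faithful normal finite trace $\tau$. Put
$$n_x(\alpha)=\tau\big(1_{(\alpha,\infty)}(|x|)\big),\qquad \|x\|_{1,\infty}=\sup_{\alpha>0}\alpha\, n_x(\alpha).$$
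We consider two settings. Each has a subalgebra $B\subset M$, the trace-preserving conditional expectation $E:M\to B$, and a weak\*-dense \*-subalgebra $\mathcal P$ of polynomials.

**Setting A: amalgamated free products.** Let $M=*_B(A_k)_{k\in I}$ be a tracial amalgamated free product. A *reduced word* is a product $y=a_1\cdots a_n$ with $n\ge1$, $a_j\in A_{k_j}\cap\ker E$ and $k_j\ne k_{j+1}$. It has length $n$ and type $(k_1,\dots,k_n)$. It *begins in* $k_1$ and *ends in* $k_n$. The algebra $\mathcal P$ is the direct sum of $B$ and the spans of the words of each type. These summands are mutually orthogonal $B$-bimodules.

For contractions $\varepsilon_k,\delta_k$ in the centre of $B$, define linear maps that vanish on $B$ and satisfy
$$H_\varepsilon y=\varepsilon_{k_1}y,\qquad H_{\varepsilon,\delta}\,y=\varepsilon_{k_1}\,y\,\delta_{k_n}^* .$$
The map $H_\varepsilon$ is the free Hilbert transform of [MR]. We have dropped the term $\varepsilon_0E$, which is contractive on every $L_p$.

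**Setting B: groups acting on trees.** Let a countable group $\Gamma$ act by isometries on a real tree $X$. Let $o\in X$ have stabilizer $\Gamma_o$. For a tracial von Neumann algebra $R$, put $M=R\bar\otimes L(\Gamma)$ and $B=R\bar\otimes L(\Gamma_o)$. Let $\mathcal P$ be the span of the elements $a\lambda_g$, with $a\in R$ and $g\in\Gamma$.

Let $\varepsilon,\delta$ be functions from $X\setminus\{o\}$ to the closed unit disc that are $\Gamma_o$-invariant and constant on connected components. Define maps that vanish on $B$ and satisfy, for $g\notin\Gamma_o$,
$$H_\varepsilon(a\lambda_g)=\varepsilon(go)\,a\lambda_g,\qquad H_{\varepsilon,\delta}(a\lambda_g)=\varepsilon(go)\overline{\delta(g^{-1}o)}\,a\lambda_g .$$
For a free group acting on its Cayley tree, $H_\varepsilon$ multiplies $\lambda_g$ by a number that depends only on the first letter of $g$.

### Previous results

Mei and Ricard [MR, Theorem 3.5] proved that $H_\varepsilon$ is bounded on $L_p$ for $1<p<\infty$ in Setting A, answering a question of Biane. They iterate a Cotlar identity and obtain
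$$\|H_\varepsilon\|_{L_p\to L_p}\le C\Big(\frac{p^2}{p-1}\Big)^{\gamma},\qquad \gamma=\log_2(1+\sqrt2)\approx1.27 .$$
Composition gives the exponent $2\gamma$ for $H_{\varepsilon,\delta}$.

González-Pérez, Parcet and Xia [GPX, Theorem B] obtained the same exponent $\gamma$ for a class of actions containing Setting B. They reach exponent $1$ when the symbol satisfies $m(g)\overline{m(g^{-1})}=-1$, as the sign function of an ordered group does. Lu and Xia [LX] have extended the $L_p$ theory to certain graph products.

At $p=1$, Randrianantoanina [R1, R2] proved the weak type inequality for the conjugation operator of a finite subdiagonal algebra. As noted in [MR], free Hilbert transforms do not in general come from such algebras. At the other endpoint, Mei, Ricard and Xu [MRX, Appendix A] showed that $H_\varepsilon$ fails to map $L_\infty$ into the row or column BMO space of the Poisson semigroup. To my knowledge, both the weak type (1,1) inequality and the true order of the $L_p$ constants have remained open.

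### New results

**Theorem 1.** *In Settings A and B, every $x\in\mathcal P$ satisfies*
$$\|H_\varepsilon x\|_{1,\infty}\le 96\,\|x\|_1,\qquad \|H_{\varepsilon,\delta}\,x\|_{1,\infty}\le 560\,\|x\|_1 .$$
*Hence both maps extend continuously from $L_1(M)$ to $L_{1,\infty}(M)$.*

Both settings are stable under tensoring with matrix algebras, so the same constants work with matrix coefficients.

**Corollary 2.** *Let $T$ be $H_\varepsilon$ or $H_{\varepsilon,\delta}$. There is an absolute constant $C$ such that*
$$\|T\|_{L_p\to L_p}\le C\,\frac{p^2}{p-1}\quad(1<p<\infty),\qquad \|Tx\|_1\le C\,\tau\big(1+|x|\log^+|x|\big).$$
*In both settings, the order $p^2/(p-1)$ cannot be improved as $p\to1$ or as $p\to\infty$.*

The numerical constants are not optimized. We do not treat the non-isometric actions or non-discrete groups that are also allowed in [GPX].

### The method

Following Helson's proof of Kolmogorov's theorem, Randrianantoanina [R1] studies the resolvent of $w+i\tilde w$ for positive $w$. It has positive real part, and its expectation can be computed. Pointwise comparisons, which are unavailable for operators, are replaced by comparisons of traces. For $w\ge1$, the positivity and the mean value identity read
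$$S:=w+\tilde w\,w^{-1}\tilde w=\big(\operatorname{Re}(w+i\tilde w)^{-1}\big)^{-1}>0,\qquad \tau(S^{-1})=\tau\big((Ew)^{-1}\big).$$

Up to sign, $S$ is a Schur complement of $\left(\begin{smallmatrix}w&\tilde w\\ \tilde w&-w\end{smallmatrix}\right)$. For unitary $\varepsilon$, the free analogue of this matrix is
$$\begin{pmatrix}w&(H_\varepsilon w)^*\\ H_\varepsilon w&H_{\varepsilon,\varepsilon}w-Ew\end{pmatrix}.$$
The word combinatorics behind the Cotlar identity of [MR] makes its quadratic form vanish on the graph of a unitary. This recovers the positivity of $S$ and one half of the mean value identity.

That half gives no upper bound for $S$. We obtain one by showing that a Fuglede–Kadison determinant increases along the Poisson semigroup. This inequality was suggested by Austin's Szegő theorem for free groups [A], but the proof does not use it.

## 2. Standard facts

A subscript $2$ on a trace denotes its tensor product with the unnormalized trace of $M_2(\mathbb C)$. Put $J=\operatorname{diag}(1,-1)$. A single operator acts diagonally on columns and matrices.

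**(F1)** [FK1] We have $n_{x^*}=n_x$, and $n_{axb}\le n_x$ for contractions $a,b$. Also $n_{x+y}(\alpha+\beta)\le n_x(\alpha)+n_y(\beta)$, so
$$\Big\|\sum_{j=1}^m x_j\Big\|_{1,\infty}\le m\sum_{j=1}^m\|x_j\|_{1,\infty}.$$
If $x=x^*$ and a projection $q$ satisfies $qxq\le\alpha q$, then $q\wedge 1_{(\alpha,\infty)}(x)=0$. Hence $\tau(1_{(\alpha,\infty)}(x))\le\tau(1-q)$.

**(F2)** [FK2] For invertible $x,y$ we have $\tau\log|xy|=\tau\log|x|+\tau\log|y|$. For every bounded $x$ we have $\tau\log|e^x|=\operatorname{Re}\tau(x)$. Along a norm-$C^1$ path of invertible self-adjoint elements,
$$\tfrac{d}{dt}\,\tau\log|x_t|=\tau(x_t'x_t^{-1}).$$

**(F3)** [BO, Appendix F] Let $e$ be the projection of $L_2(M)$ onto $L_2(B)$. The basic construction $\langle M,e\rangle$ is the commutant of the right action of $B$. It has a faithful normal semifinite trace with $\operatorname{Tr}(xey)=\tau(xy)$ for $x,y\in M$.

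**(F4)** [BD] In Setting A, the map on $\mathcal P$ that fixes $B$ and multiplies words of length $n$ by $e^{-tn}$ is completely positive for $t\ge0$. It is the amalgamated free product of the maps $e^{-t}\mathrm{id}+(1-e^{-t})E$.

## 3. Null unitaries

Let $\mathcal N$ be a von Neumann algebra and let $L=L^*\in M_2(\mathcal N)$. For a unitary $U\in\mathcal N$, put
$$V_\pm=\frac1{\sqrt2}\begin{pmatrix}1\\ \pm U\end{pmatrix},\qquad C=V_-^*LV_+ .$$
The columns $V_\pm$ are isometries with orthogonal complementary ranges. The range of $V_+$ is the graph of $U$. We call $U$ **null for $L$** if $V_-^*LV_-=0$. Equivalently, $L$ maps $\operatorname{ran}V_-$ into $\operatorname{ran}V_+$.

**Lemma 3.** *Suppose that $w:=L_{11}\ge1$ and that $U$ is null for $L$. Let $0<s<1$.*

*(a) The operator $L-s$ is invertible, and $G=(L-s)^{-1}$ satisfies $V_+^*GV_+\ge0$.*

*(b) Let $\operatorname{Tr}$ be a faithful normal semifinite trace on $\mathcal N$. Let $r\in\mathcal N$ be a projection that commutes with $U$ and $C$. If the entries of $rL(1-r)$ are $\operatorname{Tr}$-integrable, then*
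$$\operatorname{Tr}_2\big(rL(1-r)\,G\big)\le0 .$$

*Proof.* (a) Put $A=V_+^*LV_+$. Since $V_++V_-=\sqrt2\,(1,0)^{\mathsf T}$, we have $A+C+C^*=2w$. In the decomposition given by $V_+$ and $V_-$, the matrix of $L-s$ is
$$\begin{pmatrix}A-s&C^*\\ C&-s\end{pmatrix}.$$
The Schur complement of its lower right entry is
$$Q=A-s+s^{-1}C^*C=2(w-s)+s^{-1}(C-s)^*(C-s)\ \ge\ 2(1-s).$$
Thus $L-s$ is invertible, and $V_+^*GV_+=Q^{-1}\ge0$.

(b) Since $r$ commutes with $U$ and $C$,
$$rL(1-r)=V_+ZV_+^*,\qquad\text{where } Z=rA(1-r)=rQ(1-r).$$
So $Z$ is integrable, and the trace in question equals $\operatorname{Tr}(ZQ^{-1})$.

The operator $Q_2=(1-r)Q(1-r)$ is positive and invertible in its corner. Expanding $(1-r)QQ^{-1}r=0$ gives
$$(1-r)Q^{-1}r=-Q_2^{-1}Z^*Q^{-1}r .$$
Since $Z=rZ(1-r)$, we obtain
$$\operatorname{Tr}(ZQ^{-1})=-\operatorname{Tr}\big(ZQ_2^{-1}Z^*\cdot Q^{-1}\big)\le0,$$
because both factors in the last trace are positive. ∎

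The next lemma replaces the mean value identity.

**Lemma 4.** *Let $L=L^*\in M_2(M)$ with $w=L_{11}\ge1$, and put $b=Ew$. Suppose that $E$ annihilates every entry of $L-bJ$. Let $U$ be a unitary operator on $L_2(M)$ that is null for $L$ and is the identity on $L_2(B)$. Suppose that $L-bJ$ maps $L_2(B)\oplus L_2(B)$ into the graph of $U$. Then, for $0<s<1$ and $G=(L-s)^{-1}$,*
$$\tau(G_{22})\ge-\tau(b^{-1}).$$

*Proof.* In $L_2(B)\oplus L_2(B)$, take $\eta=(0,1)^{\mathsf T}$ and $\xi=-\frac12(b^{-1},b^{-1})^{\mathsf T}$. The three vectors
$$\xi,\qquad \eta-bJ\xi=\tfrac12(1,1)^{\mathsf T},\qquad (L-bJ)\xi$$
lie in the graph of $U$. Hence so does $\zeta=\eta-(L-s)\xi$.

We have $\langle L\xi,\xi\rangle=\langle bJ\xi,\xi\rangle=0$ and $\langle\eta,\xi\rangle=-\frac12\tau(b^{-1})$. Lemma 3(a) now gives
$$0\le\langle G\zeta,\zeta\rangle=\langle G\eta,\eta\rangle-2\operatorname{Re}\langle\eta,\xi\rangle+\langle(L-s)\xi,\xi\rangle=\tau(G_{22})+\tau(b^{-1})-s\|\xi\|^2 .\qquad∎$$

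## 4. A criterion for weak type

Let $\mathcal P_0\subset M$ be a linear subspace that contains $1$ and is stable under adjoints and under $E$. Let $H,D:\mathcal P_0\to M$ be linear maps. Assume that $D$ preserves adjoints, and that $Hb=0$ and $Db=b$ for $b\in\mathcal P_0\cap B$. For $w=w^*\in\mathcal P_0$, put
$$\Lambda(w)=\begin{pmatrix}w&(Hw)^*\\ Hw&-Dw\end{pmatrix}.$$

**Proposition 5.** *Assume the following for all $w\in\mathcal P_0$ with $w\ge1$ and all $0<s<1$, where $b=Ew$.*

- **(I)** *$\Lambda(w)-s$ is invertible.*
- **(II)** *$\tau\big([(\Lambda(w)-s)^{-1}]_{22}\big)\ge-\tau(b^{-1})$.*
- **(III)** *$\tau_2\log|\Lambda(w)-s|\le\tau\log(b^2-s^2)$.*

*Then every positive $x\in\mathcal P_0$ satisfies*
$$\|Hx\|_{1,\infty}\le12\,\tau(x),\qquad \|Dx\|_{1,\infty}\le35\,\tau(x).$$

*Proof.* **Step 1: positivity.** For $w\ge1$ and $0\le s<1$, put
$$S_s(w)=s+Dw+(Hw)(w-s)^{-1}(Hw)^* .$$
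Then
$$\Lambda(w)-s=F\begin{pmatrix}w-s&0\\0&-S_s(w)\end{pmatrix}F^*,\qquad F=\begin{pmatrix}1&0\\ (Hw)(w-s)^{-1}&1\end{pmatrix}.\tag{1}$$
Let $s>0$. By (I), the self-adjoint operator $S_s((1-\theta)b+\theta w)$ is invertible for every $\theta\in[0,1]$. It is norm-continuous in $\theta$ and equals $b+s>0$ at $\theta=0$. Hence $S_s(w)$ is positive and invertible. Letting $s\to0$ gives
$$S_0(w)\ge0 .\tag{2}$$

**Step 2: a trace estimate.** Write $S_s=S_s(w)$, with $s>0$. By (1), the $(2,2)$ entry of $(\Lambda(w)-s)^{-1}$ is $-S_s^{-1}$. So (II) says that $\tau(S_s^{-1})\le\tau(b^{-1})$.

Both $F$ and $F^*$ are exponentials of elements of trace zero. Therefore (1), (F2) and (III) give
$$\tau\log S_s\le2\,\tau\log b-\tau\log(w-s)\le 2\,\tau\log b-\tau(1)\log(1-s).$$

Let $\psi(t)=t^{-1}-1+\log t$. This function is nonnegative on $(0,\infty)$, vanishes at $1$, and increases on $[1,\infty)$. Since $2\log t\le t-t^{-1}$ for $t\ge1$, adding the two estimates yields
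$$\tau\,\psi(S_s)\le\tau(b-1)-\tau(1)\log(1-s).$$
Replace $\psi(t)$ by the smaller continuous function $\psi(\max(t,1))$ and let $s\to0$. Since $\psi(5)>4/5$ and $\tau(b)=\tau(w)$, we get
$$\tau\big(1_{(5,\infty)}(S_0(w))\big)\le\tfrac54\,\tau(w-1).\tag{3}$$

**Step 3: separating $H$ and $D$.** Let $x\ge0$, and put $a=\tau(x)$, $h=Hx$ and $d=Dx$. Set
$$S=S_0(1+x)=1+d+h(1+x)^{-1}h^* .$$
Applying (2) to $w=1+x/3$ gives
$$3+d+h(3+x)^{-1}h^*\ge0 .\tag{4}$$

Let $q_1=1_{[0,5]}(S)$. Let $q_2$ be the kernel projection of $1_{(1,\infty)}(x)h^*$, and put $q=q_1\wedge q_2$. By (3) and Chebyshev's inequality,
$$\tau(1-q_1)\le\tfrac54a,\qquad\tau(1-q_2)\le a,\qquad\tau(1-q)\le\tfrac94a .$$

Put $Y=qh(1+x)^{-1}h^*q$. The range of $h^*q$ lies in the spectral subspace of $x$ for $[0,1]$. On that interval, $2/(3+t)\le1/(1+t)$ and $1\le2/(1+t)$. Thus $qSq\le5q$ and (4) give
$$qdq+Y\le4q,\qquad 2qdq+Y\ge-6q,\qquad qhh^*q\le2Y .$$
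The first two inequalities imply $qdq\ge-10q$ and $Y\le14q$. Hence $qhh^*q\le28q$. Also $d\le S-1$, so $q_1dq_1\le4q_1$. By (F1),
$$n_h(\sqrt{28})\le\tfrac94a,\qquad n_d(10)\le\tfrac54a+\tfrac94a=\tfrac72a .$$
Apply these bounds to all positive multiples of $x$. Since $\frac94\sqrt{28}<12$, the proposition follows. ∎

## 5. Amalgamated free products

We work in Setting A. Let $u_k\in B$, $k\in I$, be unitaries, not necessarily central. Put
$$\mathcal P_0=\{w\in\mathcal P:\ Ew\text{ commutes with every }u_k\}.$$
For a reduced word $y$ beginning in $i$ and ending in $l$, put $Hy=u_iy$ and $Dy=-u_iyu_l^*$. For $b\in B$, put $Hb=0$ and $Db=b$. With $v_k=(1,u_k)^{\mathsf T}$, the complex-linear extension of $\Lambda$ is
$$\Lambda(y)=v_i\,y\,v_l^*,\qquad\Lambda(b)=bJ .$$

**Proposition 6.** *These data satisfy (I), (II) and (III).*

*Proof.* Fix $w\in\mathcal P_0$ with $w\ge1$, and fix $0<s<1$. Put $b=Ew$ and $L=\Lambda(w)$.

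Let $\ell_k$ and $r_k$ be the projections of $L_2(M)$ onto the closed spans of the words beginning in $k$ and ending in $k$, respectively. They belong to $\mathcal N=\langle M,e\rangle$. They commute with one another, with $e$, and with left multiplication by $B$.

**Step 1: null unitaries.** Add an index $0\notin I$, with $u_0=1$ and $v_0=(1,1)^{\mathsf T}$. For $k\in I\cup\{0\}$, define the unitary
$$U_k=u_ke+\sum_{m\in I}u_m\ell_m\in\mathcal N .$$
Fix $k$, and form $V_\pm$ and $C$ from $U_k$.

Let $\xi$ be either a reduced word beginning in $m$, or an element of $B$, in which case we set $m=k$. In both cases $\sqrt2\,V_-\xi=Jv_m\xi$. Since $b$ commutes with $u_m$,
$$\Lambda(b)Jv_m\xi=v_m\,b\xi=\sqrt2\,V_+(b\xi).$$
For a word $y$ beginning in $i$ and ending in $l$,
$$\Lambda(y)Jv_m\xi=v_i\,\xi',\qquad\text{where }\xi'=y\,(1-u_l^*u_m)\,\xi .\tag{5}$$
If $l=m$, then $\xi'=0$. If $l\ne m$, then $\xi'$ is a reduced word beginning in $i$. In either case $v_i\xi'=\sqrt2\,V_+\xi'$.

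Thus $U_k$ is null for $L$, and (I) follows from Lemma 3(a). Write $G=(L-s)^{-1}\in M_2(M)$.

**Step 2: proof of (II).** For $\beta_1,\beta_2\in B$, the vector
$$\Lambda(y)(\beta_1,\beta_2)^{\mathsf T}=v_i\,y(\beta_1+u_l^*\beta_2)$$
lies in the graph of $U_0$. The entries of $\Lambda(y)$ have expectation zero. So Lemma 4 applies with $U=U_0$.

**Step 3: cutting at the letters from $A_k$.** Let $k\in I$. The projection $r_k$ commutes with $U_k$. We claim that it also commutes with the associated operator $C$.

By Step 1, $C^*\xi$ is the sum of $b\xi$ and of words $\xi'$ as in (5). If $\xi$ is a reduced word, each nonzero $\xi'$ ends in the same index as $\xi$. If $\xi\in B$, then $m=k$, so each nonzero $\xi'$ ends in an index $l\ne k$. Therefore $C^*$ preserves both the range and the kernel of $r_k$. This proves the claim.

Next we compute $r_kL(1-r_k)$. For $m\ne k$, left multiplication by $A_m$ preserves the range of $r_k$, and hence commutes with $r_k$.

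Let $a\in A_k\cap\ker E$. It maps $B$ into the range of $r_k$. It maps a word ending in $m\ne k$ to a sum of words ending in $m$. So $r_ka(1-r_k)=ae$. Applying this also to $a^*$ gives $[r_k,a]=ae-ea$.

For a reduced word $y=a_1\cdots a_n$ of type $(k_1,\dots,k_n)$, the Leibniz rule now yields
$$[r_k,y]=\sum_{j:\,k_j=k}\big(a_1\cdots a_j\,e\,a_{j+1}\cdots a_n-a_1\cdots a_{j-1}\,e\,a_j\cdots a_n\big).$$
In each summand, the first operator has range in $\operatorname{ran}r_k$ and the second has range in $\ker r_k$. Multiplying on the left by $r_k$, we get
$$r_k\,y\,(1-r_k)=\sum_{j:\,k_j=k}a_1\cdots a_j\,e\,a_{j+1}\cdots a_n .$$
By (F3), this operator is integrable, and
$$\operatorname{Tr}\big(r_ky(1-r_k)z\big)=\#\{j:k_j=k\}\;\tau(yz)\qquad(z\in M).\tag{6}$$

Let $N$ be the length operator on $\mathcal P$: it vanishes on $B$ and multiplies words of length $n$ by $n$. The entries of $\Lambda(y)$ are words of the same type as $y$, and $r_kb(1-r_k)=0$. Summing (6) over the finitely many indices that occur in $w$, and applying Lemma 3(b) to each pair $(U_k,r_k)$, we obtain
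$$\tau_2\big(\Lambda(Nw)\,(\Lambda(w)-s)^{-1}\big)=\sum_k\operatorname{Tr}_2\big(r_kL(1-r_k)G\big)\le0 .\tag{7}$$

**Step 4: proof of (III).** Put $w_t=e^{-tN}w$. Then $Ew_t=b$, so $w_t\in\mathcal P_0$. By (F4), $w_t\ge1$. Hence (I) and (7) apply to $w_t$, and (F2) gives
$$\frac d{dt}\,\tau_2\log|\Lambda(w_t)-s|=-\tau_2\big(\Lambda(Nw_t)(\Lambda(w_t)-s)^{-1}\big)\ge0 .$$
Since $w$ is a polynomial, $\Lambda(w_t)\to bJ$ in norm as $t\to\infty$. Therefore
$$\tau_2\log|\Lambda(w)-s|\le\tau_2\log|bJ-s|=\tau\log(b^2-s^2).\qquad∎$$

## 6. Groups acting on trees

We work in Setting B. Let $u$ map $X\setminus\{o\}$ to the unitaries of $R$. Assume that $u$ is $\Gamma_o$-invariant and constant on components. Set $u(o)=1$ and $v(z)=(1,u(z))^{\mathsf T}$. Let $\mathcal P_0$ consist of those $w\in\mathcal P$ for which $Ew$ commutes with all values of $u$.

Define $H$ and $D$ by requiring $\Lambda(b)=bJ$ on $B$ and
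$$\Lambda(a\lambda_g)=v(go)\,a\lambda_g\,v(g^{-1}o)^*\qquad(g\notin\Gamma_o).$$

**Proposition 7.** *These data satisfy (I), (II) and (III).*

*Proof.* Fix $w\in\mathcal P_0$ with $w\ge1$, and put $b=Ew$ and $L=\Lambda(w)$. Every Fourier coefficient of $b$ commutes with the values of $u$. We may assume that $\Gamma\neq\Gamma_o$.

**Proof of (I) and (II).** Define a unitary on $L_2(M)$ by $U_0(c\lambda_k)=u(ko)c\lambda_k$, for $c\in R$ and $k\in\Gamma$. It is the identity on $L_2(B)$. It commutes with $b$, so it is null for $bJ$. For $g\notin\Gamma_o$,
$$\Lambda(a\lambda_g)\,Jv(ko)\,c\lambda_k=v(go)\,a\big(1-u(g^{-1}o)^*u(ko)\big)c\,\lambda_{gk}.$$
This vanishes unless $o\in[g^{-1}o,ko]$. In that case $go\in[o,gko]$, so $v(go)=v(gko)$, and the vector lies in the graph of $U_0$. Thus $U_0$ is null for $L$.

Since $v(gko)=v(go)$ for $k\in\Gamma_o$, the operator $\Lambda(a\lambda_g)$ maps $L_2(B)\oplus L_2(B)$ into the graph of $U_0$. Its entries have expectation zero. Lemmas 3(a) and 4 give (I) and (II).

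**Proof of (III).** Replace $X$ by the union of the segments joining points of $\Gamma o$. This is an invariant subtree and a countable union of segments. Let $X'$ be obtained from it by removing the countably many centres of triples of orbit points. This removes the orbit itself too.

For $z\in X'$, the set $X\setminus\{z\}$ has exactly two components. Indeed, $z$ is interior to a segment, and every component contains an orbit point, so a third component would make $z$ a centre.

Let $\Omega$ be the set of pairs $(z,Y)$, where $z\in X'$ and $Y$ is a component of $X\setminus\{z\}$. It consists of two copies of $X'$, according to whether $o\in Y$. Length measure on each copy defines a $\sigma$-finite $\Gamma$-invariant measure $\mu$. The algebra
$$\mathcal N=R\bar\otimes\big(L_\infty(\Omega)\rtimes\Gamma\big)$$
contains $M$. Its canonical trace satisfies $\operatorname{Tr}(fy)=\tau(y)\int f\,d\mu$ for bounded integrable scalar functions $f$ and $y\in M$.

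Define commuting elements of $\mathcal N$ by
$$U(z,Y)=u(z),\qquad r(z,Y)=1_{\{o\in Y\}},$$
and form $V_\pm$ and $C$ from $U$. The element $b$ commutes with $U$ and $r$. Hence $V_-^*\,bJ\,V_-=0$, and $V_+^*\,bJ\,V_-=b$ commutes with $r$.

For $g\notin\Gamma_o$, we have $2V_\pm^*\Lambda(a\lambda_g)V_-=f_\pm\lambda_g$, where
$$f_\pm(z,Y)=\big(1\pm u(z)^*u(go)\big)\,a\,\big(1-u(g^{-1}o)^*u(g^{-1}z)\big).$$
The last factor vanishes unless $go$ lies strictly between $o$ and $z$. When it does, $u(z)=u(go)$, and $o$ and $go$ lie on the same side of $z$. The first fact gives $f_-=0$. Since $\lambda_gr\lambda_g^*=1_{\{go\in Y\}}$, the second shows that $f_+\lambda_g$ commutes with $r$. So $U$ is null for $L$, and $r$ commutes with $C$.

Put $|g|=\operatorname{dist}(o,go)$ and $N(a\lambda_g)=|g|\,a\lambda_g$. Then
$$r\lambda_g(1-r)=1_{\{o\in Y,\ go\notin Y\}}\lambda_g,\qquad\mu\{o\in Y,\ go\notin Y\}=|g| .$$
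Lemma 3(b) therefore gives
$$\tau_2\big(\Lambda(Nw)(L-s)^{-1}\big)=\operatorname{Tr}_2\big(rL(1-r)(L-s)^{-1}\big)\le0 .$$

Finally,
$$\|1_{\{go\in Y\}}-1_{\{ko\in Y\}}\|_{L_2(\mu)}^2=2|g^{-1}k|.$$
By Schoenberg's theorem, $g\mapsto e^{-t|g|}$ is positive definite. Thus $e^{-tN}$ is unital and completely positive. Step 4 of the proof of Proposition 6 now applies without change. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** Suppose first that the coefficients $\varepsilon$ and $\delta$ are unitary. Let $x\in\mathcal P$ and $y=x-Ex$, so that $\|y\|_1\le2\|x\|_1$.

Given $\kappa>0$, choose a real polynomial $P$ with $\sqrt t\le P(t)\le\sqrt t+\kappa$ on $[0,\|y\|^2]$. Then
$$\hat x=\begin{pmatrix}P(yy^*)&y\\ y^*&P(y^*y)\end{pmatrix}\ \ge\ \begin{pmatrix}|y^*|&y\\ y^*&|y|\end{pmatrix}\ \ge\ 0,\qquad\tau_2(\hat x)\le4\|x\|_1+2\kappa\,\tau(1).$$

We apply the preceding sections to $(M_2(M),\tau_2)$.

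- In Setting A, this algebra is the free product of the $M_2(A_k)$ over $M_2(B)$. Take $u_k=\operatorname{diag}(\varepsilon_k,\delta_k)$.
- In Setting B, replace $R$ by $M_2(R)$. Take $u(z)=\operatorname{diag}(\varepsilon(z),\delta(z))$.

The expectation of $\hat x$ is diagonal, so it commutes with these unitaries. Thus $\hat x\in\mathcal P_0$. The $(1,2)$ entries of $H\hat x$ and $-D\hat x$ are $H_\varepsilon x$ and $H_{\varepsilon,\delta}x$, respectively. By Propositions 5–7 and (F1), letting $\kappa\to0$,
$$\|H_\varepsilon x\|_{1,\infty}\le48\|x\|_1,\qquad\|H_{\varepsilon,\delta}x\|_{1,\infty}\le140\|x\|_1 .$$

Now let the coefficients be contractions. Every $\zeta$ in the closed unit disc is the average of the two unimodular numbers
$$\vartheta(\zeta)\big(|\zeta|\pm i\sqrt{1-|\zeta|^2}\big),$$
where $\vartheta(\zeta)=\zeta/|\zeta|$ and $\vartheta(0)=1$. Apply these two Borel functions to the coefficients. This preserves centrality in Setting A and the invariance conditions in Setting B. It writes $H_\varepsilon$ as an average of two transforms with unitary coefficients, and $H_{\varepsilon,\delta}$ as an average of four. By (F1), the constants become $96$ and $560$.

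The extensions exist because $\mathcal P$ is dense in $L_1(M)$ and $L_{1,\infty}(M)$ is complete. ∎

**Proof of Corollary 2.** By orthogonality, $T$ is a contraction on $L_2(M)$. Its $L_1$ and $L_2$ extensions agree, since both are limits in measure.

Split $x$ as $x1_{(\alpha,\infty)}(|x|)+x1_{[0,\alpha]}(|x|)$. With $K=560$, we get
$$n_{Tx}(2\alpha)\le\frac K\alpha\,\tau\big(|x|1_{(\alpha,\infty)}(|x|)\big)+\frac1{\alpha^2}\,\tau\big(|x|^21_{[0,\alpha]}(|x|)\big).\tag{8}$$
For $1<p<2$, integrating against $2^pp\,\alpha^{p-1}d\alpha$ gives
$$\|Tx\|_p^p\le2^pp\Big(\frac K{p-1}+\frac1{2-p}\Big)\|x\|_p^p .$$
This proves the $L_p$ bound for $1<p\le3/2$. Complex interpolation with $L_2$ covers $3/2\le p\le2$. The $L_2$-adjoint of $T$ is the transform with the adjoint coefficients, so duality covers $p>2$.

Integrating (8) over $\alpha\ge1$, and using $n_{Tx}\le\tau(1)$ for $\alpha<1$, gives
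$$\|Tx\|_1\le2\tau(1)+2K\,\tau(|x|\log^+|x|)+2\|x\|_1 .$$
Since $t\le1+t\log^+t$, the $L\log L$ bound follows.

For optimality in Setting B, let $\mathbb Z$ act on $\mathbb R$ by translations and take $\varepsilon=\operatorname{sgn}$. In Setting A, take $L(\mathbb Z_2)*L(\mathbb Z_2)$ with $\varepsilon=(1,-1)$, and restrict to the infinite cyclic group generated by the product of the two involutions. In both cases $-iH_\varepsilon$ is the classical conjugation operator on the circle. By Pichorides [P], its $L_p$ norm is $\cot\big(\pi/(2\max(p,\frac p{p-1}))\big)$, which has order $p^2/(p-1)$. Taking $\delta=1$ gives the same conclusion for $H_{\varepsilon,\delta}$. ∎
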